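\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lmm}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{varthm}{Theorem}
\renewcommand{\thevarthm}{\Alph{varthm}}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{ntt}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Co}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Null}{\mathrm{Null}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\pt}{\mathrm{pt}}

\title[Free actions on products of lens spaces]{On free actions of elementary abelian groups on products of lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
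Let $p\geq 7$ be a prime. We construct a free smooth action of $(\mathbb Z/p)^7$ on a product of six lens spaces, each with fundamental group $\mathbb Z/p$. This disproves a conjecture of C.~Allday, according to which the rank of an elementary abelian $p$-group acting freely on a product of $k$ lens spaces is at most $k$. More generally, for every $k\geq 6$ we obtain such an action of rank $k+\lfloor (k-2)/4\rfloor$. The construction uses Euler classes in the connective image of $J$ theory.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Throughout the paper $p$ is an odd prime. We write $\mu_n\subset \Co^\times$ for the group of $n$-th roots of unity and
$$L^{2m-1}=S^{2m-1}/\mu_p$$
for the standard lens space.

The group $\mu_{p^2}/\mu_p$ acts freely on $L^{2m-1}$, so $(\Z/p)^k$ acts freely on a product of $k$ such spaces. C.~Allday~\cite{All92} conjectured that this is optimal: if $(\Z/p)^r$ acts freely on a product of $k$ lens spaces, then $r\leq k$. E.~Yal\c{c}\i n~\cite{Yal01} proved the conjecture for lens spaces of equal dimension. He also described the $p$-groups which act freely and homologically trivially on a product of $k$ lens spaces; they all have rank at most $k$. As far as we know, the general case has remained open.

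We show that the conjecture is false. Set
$$Z=L^{2p-1}\times L^{2p-1}\times L^{2p^2-1}\times L^{2p^2-1}.$$

\begin{varthm}\label{theorem:A}
Let $p\geq 7$ and $n\geq 1$. Then $(\Z/p)^{5n+2}$ acts freely and smoothly on the product $Z^n\times L^3\times L^3$ of $4n+2$ lens spaces, see Corollary~\ref{corollary: smooth}.
\end{varthm}

After multiplying by further copies of $L^3$, we get for every $k\geq 6$ a free smooth action of rank $k+\lfloor (k-2)/4\rfloor$ on a product of $k$ lens spaces. So the conjecture cannot be repaired by an additive constant. Up to homotopy, four factors are enough.

\begin{varthm}\label{theorem:B}
Let $p\geq 7$. Then $(\Z/p)^5$ acts freely on a finite-dimensional CW complex homotopy equivalent to $Z$, see Corollary~\ref{corollary: homotopy}.
\end{varthm}

Allday's conjecture is an analogue of the rank conjecture for products of spheres, for which we refer to~\cite{Car82,AB88,Han09} and, for the recent solution at the prime~$2$, to~\cite{Van26}. Our examples do not contradict the latter conjecture, and they are homologically non-trivial, as required by~\cite{Yal01}; see Remark~\ref{remark: rank}. We do not treat the primes $3$ and $5$, and we do not know the largest possible rank for a given~$k$.

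\smallskip

Let us outline the construction. We start from a $p$-group $G$ of class $2$ with a normal subgroup $C\cong(\Z/p)^4$ such that $G/C\cong(\Z/p)^5$. (The use of groups of class $2$ to obtain many generators and small abelian subgroups goes back to A.~Ol'shanskii~\cite{Ols78}.) The group $G$ acts linearly on
$$M=S^{2p-1}\times S^{2p^2-1}\times S^{2p^2-1}$$
with stabilisers of order at most $p$. Following the strategy of A.~Adem and J.~Smith~\cite{AS01}, we remove the stabilisers by passing to the total space of a spherical fibration. In fact, by a theorem of \"O.~\"Unl\"u and E.~Yal\c{c}\i n~\cite{UY13}, $G$ acts freely on $M\times S^m$ for some large $m$. However, these methods kill obstructions by increasing the dimension of the fibre. In order to identify the quotient by $C$ with a product of lens spaces, we need the fibre to be \emph{small} compared with the base.

We achieve this in two steps. First, we map each of the two large spheres in $M$ equivariantly to a sphere of dimension $2p+1$. As a result, $M$ maps to a manifold $Q$ of dimension $6p$ on which the stabilisers are still cyclic. Constructing equivariant maps that lower dimension from the vanishing of a cohomotopy Euler class is an idea used by S.~Stolz~\cite{Sto89} and D.~Meyer~\cite{Mey98} for cyclic groups. Second, in the range of dimensions of $Q$ the $p$-local homotopy groups of $S^{2p-1}$ are given by the image of~$J$. So the fibration can be recovered from a single characteristic class which is invariant under an Adams operation, and we write this class down.

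\smallskip

Section~\ref{section: prelim} collects the facts on Euler classes that we need. The equivariant map is constructed in Section~\ref{section: heisenberg} and the Euler class in Section~\ref{section: euler}. We prove Theorem~\ref{theorem:B} in Section~\ref{section: four} and deduce Theorem~\ref{theorem:A} by surgery in Section~\ref{section: smooth}.

\section{Preliminaries}\label{section: prelim}
From now on $p\geq 7$ and $q=2p-2$. We denote the homotopy quotient of a $\Gamma$-space $K$ by $K_{h\Gamma}$ and the unit sphere of a unitary representation $V$ by $S(V)$. An equivariant vector bundle over $K$ and the induced bundle over $K_{h\Gamma}$ are denoted by the same letter. Relative cohomology of a map is defined using the mapping cylinder.

\subsection{The image of \texorpdfstring{$J$}{J}}
Let $\ell$ be the Adams summand of $p$-local connective complex $K$-theory, $\pi_*\ell=\Z_{(p)}[v_1]$, $v_1\in\pi_q\ell$. Let $\psi\colon \ell\to\ell$ be the (multiplicative) Adams operation associated with a generator of $(\Z/p^2)^\times$. We recall that there is a fibre sequence
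\begin{equation}\label{equation: j}
j\to \ell\xrightarrow{\Psi}\Sigma^q\ell, \qquad v_1\Psi=\psi-1,
\end{equation}
and that the unit $S^0_{(p)}\to j$ is $(2p^2-2p-2)$-connected, the first element in the cokernel of $J$ being $\beta_1$; see e.g.~\cite[Chapters~1 and~4]{Rav86}. In particular, $H^q(j,\F_p)=0$. Since $H^q(\ell,\F_p)$ is spanned by $P^1$ of the fundamental class, $\Psi$ covers a non-zero multiple of the Steenrod operation $P^1$.

The map $S^{2b-1}\to \Omega^\infty\Sigma^\infty S^{2b-1}$ is $p$-locally $(2pb-3)$-connected, see~\cite[Chapter~XIII]{Tod62}. This gives the next lemma.

\begin{lmm}\label{lemma: connectivity}
The map $S^{2b-1}_{(p)}\to\Omega^\infty\Sigma^{2b-1}j$ is $(2p^2-3)$-connected for $b=p$ and $(2p^2-1)$-connected for $b=p+1$. \qed
\end{lmm}

\subsection{Euler classes}
Let $\theta$ be a virtual complex vector bundle of rank $b$ over a space $X$. We write $j^{\theta+n}(X)=j^n(X^{-\theta})$ for the cohomology of the Thom spectrum. By the Thom isomorphism for $\ell$, the sequence~\eqref{equation: j} gives a long exact sequence
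\begin{equation}\label{equation: les}
\cdots\to j^{\theta+n}(X)\to \ell^{2b+n}(X)\xrightarrow{\Psi_\theta}\ell^{2b+n+q}(X)\to j^{\theta+n+1}(X)\to\cdots
\end{equation}
Let $\bar x$ denote the image of $x\in\ell^*(X)$ in $H^*(X,\F_p)$, and let $s_{p-1}(\theta)$ be the $(p-1)$-st power sum of the Chern roots. Then, up to a fixed non-zero constant,
\begin{equation}\label{equation: steenrod}
\overline{\Psi_\theta x}=P^1\bar x-s_{p-1}(\theta)\,\bar x.
\end{equation}

\begin{dfn}
Represent a class $\gamma\in j^\theta(X)$ by a section of the bundle over $X$ with fibres $\Omega^\infty(S^{\theta_x}\wedge j)$. We denote by $\Null(\gamma)\to X$ the space of vertical paths from this section to the zero section.
\end{dfn}

The fibre of $\Null(\gamma)\to X$ is $\Omega^\infty\Sigma^{2b-1}j$. Its fundamental class transgresses, up to sign, to the image of $\gamma$ in $H^{2b}(X,\Z_{(p)})$.

If $V$ is a vector bundle, then the inclusion $S^0\to S^V$ defines the \emph{Euler class} $\gamma(V)\in j^V(X)$, which lifts the Euler class $e(V)\in\ell^*(X)$. Sending a unit vector to the ray through it, we obtain a fibrewise map
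\begin{equation}\label{equation: ray}
S(V)\to\Null(\gamma(V)).
\end{equation}
After localising the fibres at $p$, it becomes the map of Lemma~\ref{lemma: connectivity}.

\begin{lmm}\label{lemma: obstruction}
Let $X'\to X$ be a map, let $f\in\ell^{2b}(X)$, and let $\gamma'\in j^\theta(X')$ be a lift of $f|_{X'}$. There is a lift $o\in\ell^{2b+q}(X,X')$ of $\Psi_\theta f$ with the following property. If a map of pairs $(B,B')\to (X,X')$ kills $o$, then $\gamma'|_{B'}$ extends to a class in $j^\theta(B)$ which lifts $f|_B$.
\end{lmm}

\begin{proof}
Represent $f$ by a section which over $X'$ is the image of a section representing $\gamma'$. By~\eqref{equation: j}, $\Psi_\theta f$ then comes with a null-homotopy over $X'$, and this defines $o$. An extension of the null-homotopy from $B'$ to $B$ gives the required class.
\end{proof}

\subsection{Elementary abelian groups}
We only use $\ell$-cohomology of homotopy quotients of finite complexes by finite groups. For these spaces the skeletal filtration is complete and Hausdorff.

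Fix a complex orientation of $\ell$. For degree reasons, all monomials of its formal group law $F$ have degree $\equiv 1 \pmod{p-1}$. Hence $[\omega](x)=\omega x$ for each $(p-1)$-st root of unity $\omega\in\Z_p$, and $F(x,y)$ is a unit multiple of $x+y$. Moreover,
$$[p](x)=x\,\varphi(v_1x^{p-1}),\qquad \varphi(y)=p+uy+\cdots,\quad u\in\Z_{(p)}^\times.$$

Let $H$ be a group of order $p$ and let $t\in\ell^2(BH)$ be the Euler class of a non-trivial character. Then $\ell^*(BH)=\ell^*[[t]]/([p](t))$, and the other non-trivial characters have Euler classes $\omega t$. For $n\geq 1$ the group $\ell^{2n}(BH)$ is a free $\Z_p$-module on $t^n$, and its reduction modulo $p$ is $H^{2n}(BH,\F_p)$. The multiplications by $t$ and by $v_1$ are injective on these groups.

\begin{lmm}\label{lemma: cyclic}
Let $\theta$ be a virtual representation of $H$ of rank $b\geq 1$ in which the trivial character has multiplicity zero. Then $\Psi_\theta$ vanishes on $\ell^{2b}(BH)$.
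\end{lmm}

\begin{proof}
Write $\theta=V-V'$, where $V$ and $V'$ have no trivial summands. For $x\in\ell^{2b}(BH)$ we have $x\,e(V')=c\,e(V)$ with $c\in\Z_p$. View $x$, $e(V)$, $e(V')$ as classes on the Thom spectra of $-\theta$, $-V$, $-V'$. The last two come from $j$, so they are fixed by $\psi$. Therefore $(\psi x-x)e(V')=0$, and so $\Psi_\theta x=0$.
\end{proof}

\begin{ntt}\label{notation: U}
Let $U=(\Z/p)^3$ with basis $u_1,u_2,u_3$. Let $\lambda_1,\lambda_2,\lambda_3$ be the dual characters and $t_1,t_2,t_3\in\ell^2(BU)$ their Euler classes. We set
$$D_{ik}=t_i^pt_k-t_it_k^p,\qquad V_k=\lambda_k\oplus\bigoplus_{a\in\F_p}\lambda_1\lambda_k^a\quad (k=2,3).$$
\end{ntt}

\begin{lmm}\label{lemma: dickson}
\begin{enumerate}
\item The class $e(V_k)$ is a unit multiple of $D_{1k}$, and $v_1D_{ik}=0$.
\item Let $a\in\ell^{2n}(BU)$, $n\geq 1$, be a power series in $t_1,t_2,t_3$ which restricts to zero on every subgroup of order $p$. Then $\bar a=\sum_{i<k}\bar q_{ik}\bar D_{ik}$ for some homogeneous $\bar q_{ik}\in\F_p[t_1,t_2,t_3]$. For any homogeneous integral lifts $q_{ik}$ of these polynomials, $a=\sum_{i<k} q_{ik}D_{ik}$.
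\end{enumerate}
\end{lmm}

\begin{proof}
Up to a unit, $e(V_k)=t_kt_1\prod_\omega(t_1+\omega t_k)=D_{1k}$. The class
$$t_it_k\bigl(\varphi(v_1t_i^{p-1})-\varphi(v_1t_k^{p-1})\bigr)$$
is zero, and it is a unit multiple of $v_1D_{ik}$. This proves the first part.

In the second part, the polynomial $\bar a$ vanishes on $\PP^2(\F_p)$, and the homogeneous ideal of this set is generated by the $\bar D_{ik}$. Since $pt_i$ is $v_1$ times a power series, we have $a-\sum q_{ik}D_{ik}=v_1a'$ for a power series $a'$. The $D_{ik}$ restrict to zero on subgroups of order $p$, hence so does $a'$. We repeat the argument for $a'$ and use $v_1D_{ik}=0$ to get $v_1a'=v_1^2a''=\cdots$. So $v_1a'$ has infinite filtration and is zero.
\end{proof}

\subsection{Spherical fibrations}
Let $\Gamma$ be a finite $p$-group and let $K$ be a simply connected finite $\Gamma$-CW complex of dimension $d$ with stabilisers of order at most $p$. We call a class $f\in H^{2p}(K_{h\Gamma},R)$, where $R=\Z$ or $\Z_{(p)}$, \emph{effective} if it restricts to a generator of $H^{2p}(B\Gamma_x,R)$ for every $x\in K$.

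\begin{lmm}\label{lemma: periodicity}
Let $f$ be effective and let $\pi$ be an $R[\Gamma]$-module. Then the multiplication $f\colon H^n(K_{h\Gamma},\pi)\to H^{n+2p}(K_{h\Gamma},\pi)$ is surjective for $n\geq d$ and injective for $n>d$.
\end{lmm}

\begin{proof}
The assertion says that the homotopy fibre of the multiplication by $f$ on cochains, graded as in the Gysin sequence, has no cohomology above degree $d+2p-1$. For a single orbit this is the periodicity of the cohomology of a cyclic group. The general case follows by induction on equivariant cells.
\end{proof}

\begin{prop}\label{proposition: realisation}
Suppose that $d+2p\leq 2p^2-2$. Let $\theta$ be a virtual bundle of rank $p$ over $K_{h\Gamma}$ and let $\gamma\in j^\theta(K_{h\Gamma})$ be a class whose image $f\in H^{2p}(K_{h\Gamma},\Z_{(p)})$ is effective. Then there is a $(2p^2-3)$-connected fibration $T\to\Null(\gamma)$ such that the fibre of $T\to K_{h\Gamma}$ is $S^{2p-1}_{(p)}$.
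\end{prop}

\begin{proof}
Set $S=S^{2p-1}_{(p)}$. We construct a tower of fibrations $T_n$ over $K_{h\Gamma}$, $n\geq 2p^2-2$, whose fibres $\Phi_n$ receive $(n-1)$-connected maps from $S$. By Lemma~\ref{lemma: connectivity}, we can start with $\Null(\gamma)$.

Given $T_n$, consider the $\Z_{(p)}[\Gamma]$-module $\pi=H_n(\Phi_n,\Z_{(p)})\cong\pi_n(\Phi_n,S)$ and the Leray--Serre spectral sequence of $T_n\to K_{h\Gamma}$ with coefficients in $\pi$. Below the row $n$, only the rows $0$ and $2p-1$ are non-zero, and the differential between them is the multiplication by $\pm f$. By Lemma~\ref{lemma: periodicity}, both rows vanish in total degree $n+1$ after this differential. Therefore, the invariant class $\mathrm{id}\in H^n(\Phi_n,\pi)$ extends to a class in $H^n(T_n,\pi)$. Let $T_{n+1}\to T_n$ be the fibration with fibre $K(\pi,n-1)$ classified by this extension. The map $S\to\Phi_n$ lifts to $\Phi_{n+1}$ and the lift is $n$-connected. We take $T$ to be the homotopy limit of the tower.
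\end{proof}

\section{Heisenberg group}\label{section: heisenberg}
Let $W=\Co^p$ with basis $w_x$, $x\in\F_p$, and define unitary operators by
$$\mathsf a\,w_x=e^{2\pi i x/p}w_x,\qquad \mathsf b\,w_x=w_{x+1}.$$
They have order $p$ and their commutator generates $\mu_p$. Let $\mathcal H$ be the group generated by $\mathsf a$, $\mathsf b$ and the scalars $S^1$, and set $E=\mathcal H/S^1\cong(\Z/p)^2$. A lift of a non-trivial element of $E$ has $p$ distinct eigenvalues, and $E$ permutes its eigenlines transitively. So, if $\Sigma_n\subset\PP(W^{\oplus n})$ is the set of points with non-trivial stabiliser, then
\begin{equation}\label{equation: singular}
(\Sigma_n)_{hE}\simeq\coprod_{H}BH\times\PP^{n-1},
\end{equation}
where $H$ runs over the $p+1$ subgroups of $E$ of order $p$.

\begin{lmm}\label{lemma: relations}
Let $\lambda,\lambda'$ be a basis of the character group of $E$, with Euler classes $t,t'$. Let $i\colon O\hookrightarrow\PP(W)$ be the fixed set of $\ker\lambda$. Then in $\ell^*(\PP(W)_{hE})$ we have
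$$t^pt'-t\,t'^p=0,\qquad t'\cdot i_*(1)=t^{p-1}t'-t'^p.$$
\end{lmm}

\begin{proof}
The action on $\PP(W)\setminus\Sigma_1$ is free, so the restriction to $(\Sigma_1)_{hE}$ is injective in degrees greater than $2p-2$. The class $i_*(1)$ restricts to $\prod_\omega\omega t'=-t'^{p-1}$ on the component $H=\ker\lambda$, where $t=0$. It restricts to zero on the other components, where $t'$ is $0$ or $\omega t$. Both identities follow.
\end{proof}

\begin{lmm}\label{lemma: even}
The groups $\ell^*(\PP(W^{\oplus p})_{hE})$ are concentrated in even degrees and have no $v_1$-torsion.
\end{lmm}

\begin{proof}
By a theorem of I.~Leary~\cite{Lea91}, the ring $H^*(B\mathcal H,\Z)$ is concentrated in even degrees. The multiplication $S^1\times\mathcal H\to\mathcal H$ induces an injective ring homomorphism $H^*(B\mathcal H,\Z)\to H^*(B\mathcal H,\Z)[h]$, which sends the Euler class of $W^{\oplus p}$ to a monic polynomial in $h$. So this Euler class is not a zero divisor. By the Gysin sequence, the integral cohomology of $\PP(W^{\oplus p})_{hE}\simeq S(W^{\oplus p})_{h\mathcal H}$ is even. Hence the Atiyah--Hirzebruch spectral sequence degenerates, and the lemma follows.
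\end{proof}

\begin{prop}\label{proposition: compression}
Let $V$ be a sum of $p+1$ non-trivial characters of $E$ with distinct kernels. Then there is an $E$-equivariant continuous map
$$\PP^{p^2-1}=\PP(W^{\oplus p})\to S(V)=S^{2p+1}.$$
\end{prop}

\begin{proof}
Set $X=\PP(W^{\oplus p})_{hE}$ and $X'=(\Sigma_p)_{hE}$. Every $H$ has fixed points on $S(V)$, so there is an equivariant map $s\colon\Sigma_p\to S(V)$ which is constant on each connected component. By~\eqref{equation: ray}, it gives a section of $\Null(\gamma(V))$ over $X'$. The obstruction to extending this section over $X$ is a class $\delta\in j^V(X,X')$ which lifts $\gamma(V)$. We claim that $\delta=0$.

First, $\gamma(V)=0$ in $j^V(X)$. Indeed, $v_1e(V)=0$ as in Lemma~\ref{lemma: dickson}, so $e(V)=0$ by Lemma~\ref{lemma: even}. By the same lemma and~\eqref{equation: les}, the map $j^V(X)\to\ell^{2p+2}(X)$ is injective.

It remains to show that $j^{V-1}(X)\to j^{V-1}(X')$ is surjective. For both spaces the odd $\ell$-cohomology vanishes, so $j^{V-1}$ is the cokernel of $\Psi_V\colon\ell^{2p}\to\ell^{4p-2}$. We thus have to check that
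\begin{equation}\label{equation: surjective}
\ell^{4p-2}(X')=\Psi_V\,\ell^{2p}(X')+\mathrm{im}\,\ell^{4p-2}(X).
\end{equation}
By~\eqref{equation: singular} and the Nakayama lemma over $\Z_p$, it suffices to do this modulo $p$. Let $h$ be the hyperplane class of $\PP^{p-1}$. On the component $BH\times\PP^{p-1}$, the reduction of the left hand side has the basis $t^{2p-1-i}h^i$, $0\leq i\leq p-1$. On this component $s_{p-1}(V)=pt^{p-1}=0$, so by~\eqref{equation: steenrod} the operator $\Psi_V$ reduces to a non-zero multiple of $P^1$. We have
$$P^1(t^{p-i}h^i)=-i\,t^{2p-1-i}h^i,\qquad 1\leq i\leq p-1.$$
Next, multiply the Euler classes of the $p$ summands of $V$ which are non-trivial on $H$, taking one of them to the power $p$. The product comes from $BE$. It restricts to a non-zero multiple of $t^{2p-1}$ on our component and to zero on the others. This proves~\eqref{equation: surjective}, and so $\delta=0$.

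For an integer $d\equiv 1\pmod p$, $d>0$, raising the coordinates to the $d$-th power and normalising defines an equivariant self-map of $S(V)$ of degree $d^{p+1}$. Let $S_\infty$ be the telescope of a sequence of these maps in which every $d$ occurs infinitely often. It is an $E$-space, and $S(V)\to S_\infty$ is a localisation at $p$. So the map~\eqref{equation: ray} factors through the bundle with fibre $S_\infty$, and the resulting map to $\Null(\gamma(V))$ is $(2p^2-1)$-connected by Lemma~\ref{lemma: connectivity}. The space $\PP(W^{\oplus p})$ is obtained from $\Sigma_p$ by attaching free cells of dimension at most $2p^2-2$. Therefore, $s$ extends to an equivariant map $\PP(W^{\oplus p})\to S_\infty$. By compactness, its image lies in a finite part of the telescope, which retracts equivariantly onto $S(V)$.
\end{proof}

\section{The Euler class}\label{section: euler}
We use Notation~\ref{notation: U}. Let $U$ act on $P=\PP(W)$ so that $u_1,u_2,u_3$ act as $1,\mathsf a,\mathsf b$, respectively. We set
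$$Q=P\times S(V_2)\times S(V_3),\qquad \dim Q=6p.$$
A stabiliser of a point of $Q$ has cyclic image in each of the three quotients $U/\langle u_i\rangle$. A subgroup of rank $2$ maps isomorphically onto at least one of them. So all stabilisers have order at most $p$.

Set $A=\langle u_1\rangle$ and $N=\langle u_1,u_3\rangle$. Let $i\colon O\hookrightarrow P$ be the fixed set of $u_3$, $O\cong U/N$, and write $\reg=1+\lambda_1+\cdots+\lambda_1^{p-1}$. Using the Gysin map $i_*\colon R(N)\to K_U(P)$, we define virtual bundles of rank $p$ over $P$ by
\begin{equation}\label{equation: theta}
\theta_0=V_2-1,\qquad \theta=\theta_0+i_*(\lambda_3\cdot\reg).
\end{equation}

\begin{lmm}\label{lemma: fibres}
If a subgroup $H\subset U$ of order $p$ fixes $x\in P$, then the trivial character of $H$ has multiplicity zero in $\theta_x$.
\end{lmm}

\begin{proof}
Its multiplicity in $\theta_0$ is $p$ if $H=\langle u_3\rangle$, and zero otherwise. The second summand of $\theta$ vanishes outside $O$. For $x\in O$ we have $T_xP=\lambda_3+\cdots+\lambda_3^{p-1}$. The $K$-theoretic Euler class of this representation takes the value $p$ on $N\setminus A$ and $0$ on $A$. So the character of the fibre of $i_*(\lambda_3\cdot\reg)$ at $x$ equals $p^2\lambda_3$ on the non-trivial elements of $\langle u_3\rangle$ and vanishes on the rest of $N$. It contributes $-p$ to the multiplicity if $H=\langle u_3\rangle$, and zero otherwise.
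\end{proof}

The group $A$ acts trivially on $P$. Let $\kappa\colon P\to S^{2p-2}$ be the collapse onto the top cell followed by a map of degree $p$. Let $b\in\widetilde K(S^{2p-2})$ and $\sigma\in\widetilde\ell^{\,2p-2}(S^{2p-2})$ be the classes of a point. Since $O$ consists of $p$ points, the restriction of $\theta$ to $P_{hA}=BA\times P$ is isomorphic to $\kappa^*\theta'$, where
$$\theta'=p\lambda_1+\reg\otimes b$$
is a virtual bundle over $BA\times S^{2p-2}$. We fix such an isomorphism.

\begin{lmm}\label{lemma: sphere}
There is $c\in p\Z_p$ such that $t_1^p+c\,t_1\sigma$ lifts to a class $\gamma'\in j^{\theta'}(BA\times S^{2p-2})$. The restriction of $\gamma'$ to $BA\times\pt$ is $\gamma(p\lambda_1)$.
\end{lmm}

\begin{proof}
Over $BA\times\pt$ the class $t_1^p=e(p\lambda_1)$ lifts to $j$. Hence
$$\Psi_{\theta'}(t_1^p)=w\sigma,\qquad \Psi_{\theta'}(t_1\sigma)=w'\sigma,\qquad w,w'\in\ell^{2p}(BA)=\Z_p\,t_1^p.$$
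We have $s_{p-1}(\theta')=p\,t_1^{p-1}+p\,s_{p-1}(b)\equiv 0 \pmod p$, $P^1t_1^p=0$ and $P^1(t_1\sigma)=t_1^p\sigma$. By~\eqref{equation: steenrod}, $w$ is divisible by $p$ and $w'$ is a generator. We define $c$ by $w+cw'=0$. The last assertion holds because $j^{p\lambda_1}(BA)\to\ell^{2p}(BA)$ is injective.
\end{proof}

\begin{lmm}\label{lemma: form}
There is a homogeneous polynomial $f_0\in\Z[t_1,t_2,t_3]$ of degree $p$ which has no zeros in $\PP^2(\F_p)$ and satisfies $f_0\equiv t_1^p$ modulo $(t_2,t_3)^2$.
\end{lmm}

\begin{proof}
The elements of trace zero in $\F_{p^p}$ form an $\F_p$-subspace of dimension $p-1\geq 3$ which contains $1$. Choose $x,y$ in this subspace such that $1,x,y$ are linearly independent. The norm of $t_1+xt_2+yt_3$ has both properties over $\F_p$, and we lift it to $\Z$.
\end{proof}

We set
$$f=f_0(t_1,t_2,t_3)+c\,t_1\cdot i_*(1)\in\ell^{2p}(P_{hU}).$$
The restriction of $f$ to $BA\times P$ is $\kappa^*(t_1^p+c\,t_1\sigma)$, so it lifts to $\kappa^*\gamma'$.

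\begin{lmm}\label{lemma: decomposition}
There is a decomposition
$$\Psi_\theta f=q_2D_{12}+q_3D_{13}\in\ell^{4p-2}(P_{hU}),$$
where $q_2,q_3$ are integral polynomials in the ideal $(t_2,t_3)$.
\end{lmm}

\begin{proof}
Over $(P\setminus O)_{hU}$ we have $\theta\cong\theta_0$ and $f=f_0$. By the Gysin sequence,
$$\Psi_\theta f=\Psi_{\theta_0}f_0+i_*(z),\qquad z\in\ell^{2p}(BN).$$
Both $\theta_0$ and $f_0$ are pulled back from the classifying space of a torus, so $\Psi_{\theta_0}f_0$ is a power series in $t_1,t_2,t_3$. The class $z$ is a power series in $t_1,t_3$, because the even part of $H^*(BN,\Z)$ is generated by $t_1$ and $t_3$.

Let us restrict to $BA\times P$. The class $\Psi_\theta f$ vanishes there by Lemma~\ref{lemma: sphere}. The class $\Psi_{\theta_0}f_0$ vanishes too, since $\theta_0|_A=p\lambda_1$ and $f_0|_A=t_1^p$. The class $i_*(z)$ restricts to $p\,z|_{BA}\cdot[\pt]$. As $\ell^{2p}(BA)$ is torsion free, $z|_{BA}=0$. So $z=t_3z'$ for a power series $z'$. By the projection formula and Lemma~\ref{lemma: relations}, $\Psi_\theta f$ is the image of the power series
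$$a=\Psi_{\theta_0}f_0+z'\,(t_2^{p-1}t_3-t_3^p)\in\ell^{4p-2}(BU).$$

Every subgroup $H$ of order $p$ has a fixed point on $P$. Restricting to this point, we get $a|_{BH}=0$ by Lemmas~\ref{lemma: fibres} and~\ref{lemma: cyclic}. By Lemma~\ref{lemma: dickson}, we have $a=\sum q_{ik}D_{ik}$.

Modulo $p$ we have $s_{p-1}(\theta_0)=t_2^{p-1}+\sum_{x\in\F_p}(t_1+xt_2)^{p-1}=0$, and $P^1\bar f_0$ lies in $(t_2,t_3)^2$. Hence $\bar a\in(t_2,t_3)^2$. Modulo this ideal $\bar D_{1k}\equiv t_1^pt_k$ and $\bar D_{23}\equiv 0$. So $\bar q_{12}$ and $\bar q_{13}$ lie in $(t_2,t_3)$, and we choose their lifts in the same ideal. Finally, $D_{23}$ vanishes on $P_{hU}$ by Lemma~\ref{lemma: relations}.
\end{proof}

Set $\widetilde Q=L^{2p-1}\times S(V_2)\times S(V_3)$, where $A$ acts trivially on the first factor. The projection $L^{2p-1}=S(W)/\mu_p\to P$ induces a map $\widetilde Q_{hA}\to Q_{hU}$.

\begin{prop}\label{proposition: euler}
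There is a class $\gamma\in j^\theta(Q_{hU})$ such that
\begin{enumerate}
\item its image in $H^{2p}(Q_{hU},\Z_{(p)})$ is effective;
\item over $\widetilde Q_{hA}$ there is an isomorphism of virtual bundles $\theta\cong p\lambda_1$ which takes $\gamma$ to $\gamma(p\lambda_1)$.
\end{enumerate}
\end{prop}

\begin{proof}
We apply Lemma~\ref{lemma: obstruction} to the pair $(P_{hU},P_{hA})$ and the classes $f$ and $\kappa^*\gamma'$. The odd $\ell$-cohomology of $P_{hA}=BA\times P$ vanishes, so $o$ is the unique lift of $\Psi_\theta f$ to the relative group. The classes $q_2,q_3$ of Lemma~\ref{lemma: decomposition} vanish on $P_{hA}$, so they have relative lifts $\tilde q_2,\tilde q_3$. Therefore,
$$o=\tilde q_2D_{12}+\tilde q_3D_{13}.$$
The bundles $V_2$ and $V_3$ have nowhere vanishing sections over $Q_{hU}$. By Lemma~\ref{lemma: dickson}, $D_{12}=D_{13}=0$ in $\ell^*(Q_{hU})$, so $o$ vanishes on $(Q_{hU},Q_{hA})$. We obtain a class $\gamma$ which lifts $f$ and restricts to the pullback of $\gamma'$ on $Q_{hA}$. Since $p$ divides $c$, the first property follows from Lemma~\ref{lemma: form}.

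For the second property, by Lemma~\ref{lemma: sphere} it suffices to show that the composite
$$L^{2p-1}\to P\xrightarrow{\kappa}S^{2p-2}$$
is null-homotopic. This map lies in the stable range. It is zero on $H^{2p-2}$, because $\kappa$ has degree $p$ and $H^{2p-2}(L^{2p-1},\Z)=\Z/p$. The remaining obstruction has order at most $2$, so it is detected on the covering $S^{2p-1}\to L^{2p-1}$ of odd degree. There it is $p(p-1)\eta=0$, since the top cell of $\PP^p/\PP^{p-2}$ is attached by $(p-1)\eta$.
\end{proof}

We have $8p\leq 2p^2-2$, so Proposition~\ref{proposition: realisation} applies to $\gamma$. Let $T\to\Null(\gamma)$ be the resulting fibration, and let $\widetilde T$ be the pullback of $T\to Q_{hU}$ to $\widetilde Q_{hA}$.

\begin{cor}\label{corollary: standard}
Over $\widetilde Q_{hA}$, the map $S(p\lambda_1)\to\Null(\gamma)$ given by~\eqref{equation: ray} and Proposition~\ref{proposition: euler} lifts to a fibrewise $p$-localisation $S(p\lambda_1)\to\widetilde T$.
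\end{cor}

\begin{proof}
The total space of the sphere bundle is homotopy equivalent to the manifold $(S(p\lambda_1)\times\widetilde Q)/A$ of dimension $8p\leq 2p^2-3$. So a lift exists. It induces an isomorphism on $\pi_{2p-1}\otimes\Z_{(p)}$ of the fibres.
\end{proof}

\section{A product of four lens spaces}\label{section: four}
Let $G$ be the group of triples of unitary operators on $W$ generated by the scalars $(\mu_{p^2})^3$ and the elements
$$g_1=(1,\mathsf a,\mathsf a),\qquad g_2=(\mathsf a,\mathsf b,1),\qquad g_3=(\mathsf b,1,\mathsf b).$$
We identify $G/(\mu_{p^2})^3$ with $U$ by $g_i\mapsto u_i$. Set
$$C=(\mu_p)^3\times\langle g_1\rangle\cong(\Z/p)^4.$$
The elements $g_i$ have order $p$ and their commutators lie in $(\mu_p)^3$. Since $|G|=p^9$, the subgroup $C$ is normal and
\begin{equation}\label{equation: quotient}
G/C\cong(\Z/p)^5.
\end{equation}

The group $G$ acts on
$$M=S(W)\times S(W^{\oplus p})\times S(W^{\oplus p}).$$
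On the projectivisations of the second and the third factor it acts through $U/\langle u_3\rangle$ and $U/\langle u_2\rangle$, respectively. So the Hopf maps and Proposition~\ref{proposition: compression} give a $G$-equivariant map $M\to Q$. The scalars act freely on $M$, hence each stabiliser in $M$ embeds in a stabiliser in $Q$. We obtain a commutative square
\begin{equation}\label{equation: square}
\begin{array}{ccc}
M_{hC}&\longrightarrow&\widetilde Q_{hA}\\
\downarrow&&\downarrow\\
M_{hG}&\longrightarrow&Q_{hU}.
\end{array}
\end{equation}

\begin{lmm}\label{lemma: product}
The group $C$ acts freely on $S(p\lambda_1)\times M$, and the quotient is diffeomorphic to $Z$.
\end{lmm}

\begin{proof}
The subgroup $(\mu_p)^3$ acts freely with quotient
$$S(p\lambda_1)\times L^{2p-1}\times L^{2p^2-1}\times L^{2p^2-1}.$$
The element $g_1$ acts freely on the first factor and trivially on the second. On each of the last two factors it acts through the representation $p\cdot\reg$. So it suffices to show that the vector bundle $p\cdot\reg$ over $S(p\lambda_1)/A=L^{2p-1}$ is trivial. Its rank is in the stable range, and $(1-\lambda_1)^p=0$ in $K(L^{2p-1})$.

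Evaluation at $u_1$ identifies the augmentation ideal of $R(A)$ with the ideal $(1-\zeta)\subset\Z[\zeta]$, where $\zeta=e^{2\pi i/p}$. It sends $p\cdot\reg-p^2$ to $-p^2$, which is a unit multiple of $(1-\zeta)^{2p-2}$. Therefore, $p\cdot\reg-p^2$ is divisible by $(1-\lambda_1)^p$.
\end{proof}

\begin{prop}\label{proposition: fibration}
There is an oriented fibration $\xi\colon Y\to M_{hG}$ with fibre $S^{2p-1}$ whose fibrewise $p$-localisation is the pullback of $T$. Its restriction to $M_{hC}$ is equivalent to $S(p\lambda_1)$, compatibly with Corollary~\ref{corollary: standard}.
\end{prop}

\begin{proof}
Oriented fibrations with fibre $S^{2p-1}$ are classified by a simply connected space $BSG(2p)$, and those with fibre $S^{2p-1}_{(p)}$ by its localisation $BSG(2p)_{(p)}$, see~\cite{May80}. The pullback of $T$ defines a map $M_{hG}\to BSG(2p)_{(p)}$. By~\eqref{equation: square} and Corollary~\ref{corollary: standard}, its restriction to $M_{hC}$ has a lift to $BSG(2p)$ which classifies $S(p\lambda_1)$.

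The obstructions to extending this lift lie in the groups $H^*(M_{hG},M_{hC};\pi)$ with constant coefficients $\pi$ on which $p$ is invertible. The $p$-group $G$ acts trivially on $H_*(M,\Z)$, so $M_{hC}\to M_{hG}$ is a $\Z[1/p]$-homology equivalence. Hence these groups vanish.
\end{proof}

We have $\pi_1(Y)=G$. Let $Y_C\to Y$ be the covering which corresponds to $C$. By Proposition~\ref{proposition: fibration} and Lemma~\ref{lemma: product},
\begin{equation}\label{equation: cover}
Y_C\simeq (S(p\lambda_1)\times M)/C\cong Z.
\end{equation}

\begin{cor}\label{corollary: homotopy}
The space $Y$ is finitely dominated. In particular, $(\Z/p)^5$ acts freely on a finite-dimensional CW complex homotopy equivalent to $Z$.
\end{cor}

\begin{proof}
The Euler class of $\xi$ is effective by Proposition~\ref{proposition: euler}. By Lemma~\ref{lemma: periodicity} and the Gysin sequence, $H^n(Y,\pi)=0$ for $n\geq\dim M+2p$ and every $\Z[G]$-module $\pi$. The group $\pi_1(Y)$ is finite and the universal cover of $Y$ has finitely generated homology. By~\cite{Wal65}, $Y$ is finitely dominated and homotopy equivalent to a finite-dimensional CW complex. The assertion follows from~\eqref{equation: quotient} and~\eqref{equation: cover}.
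\end{proof}

\begin{rmk}\label{remark: rank}
The elements $g_2$ and $g_3$ do not commute with $g_1$, so the action on $H_1(Z,\Z)=C$ is non-trivial. The group $G$ acts freely on the universal cover of $Y$, which is homotopy equivalent to a product of four spheres. Every abelian subgroup of $G$ has cyclic image in $U$, so $G$ has rank $4$, in agreement with the rank conjecture for spheres.
\end{rmk}

\section{Smooth actions}\label{section: smooth}
We construct a normal invariant for $Y$ which restricts to that of the manifold $Z$, and then apply surgery. We use the symbols $\xi$, $\theta$ and $TM$ also for the pullbacks to $Y$. Over $Y_C$ we have the identification of $\xi$ with $S(p\lambda_1)$ and the isomorphism of virtual vector bundles $p\lambda_1\cong\theta$.

\begin{lmm}\label{lemma: stable}
The resulting stable fibre homotopy equivalence between $\xi$ and $\theta$ over $Y_C$ extends to $Y$.
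\end{lmm}

\begin{proof}
We first work locally at $p$. Let $S^T$ be the fibrewise unreduced suspension of $T\to Q_{hU}$. The map $T\to\Null(\gamma)$ is adjoint to a fibrewise stable map
$$S^T\to S^\theta\wedge j.$$
Over $\widetilde Q_{hA}$, Corollary~\ref{corollary: standard} identifies it with the unit $S^{p\lambda_1}_{(p)}\to S^{p\lambda_1}\wedge j$. So there we have a lift to $S^\theta_{(p)}$, which is the given equivalence.

Pull these data back to the pair $(T,\widetilde T)$. The obstructions to extending the lift over $T$ lie in $H^n(T,\widetilde T;\pi_{n-1}\Phi)$, where $\Phi$ is the fibre of $S^0_{(p)}\to j$. The coefficients vanish for $n<2p^2-2p-1$. The $p$-local cohomology of $T$ and of $\widetilde T$ vanishes above degree $8p$, by Lemma~\ref{lemma: periodicity} and Corollary~\ref{corollary: standard}, respectively. Since $8p+1<2p^2-2p-1$ for $p\geq 7$, the lift extends. Pulling it back along $(Y,Y_C)\to(T,\widetilde T)$, we obtain the required equivalence at $p$.

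By the Gysin sequence, $G$ acts unipotently on the $\Z[1/p]$-homology of the universal cover of $Y$, and so it acts trivially. Hence $Y_C\to Y$ is a $\Z[1/p]$-homology equivalence. As in Proposition~\ref{proposition: fibration}, the $p$-local equivalence lifts to an integral one relative to $Y_C$.
\end{proof}

\begin{prop}\label{proposition: normal}
The space $Y$ is a Poincar\'e complex. There are a virtual vector bundle $\nu$ over $Y$ and a class $\rho\in\pi_0(Y^\nu)$ of degree one which, on passing to the covering $Y_C\simeq Z$, give the normal bundle of $Z$ and its Pontryagin--Thom collapse.
\end{prop}

\begin{proof}
Let $X\to M$ be the universal cover of $Y\to M_{hG}$ and set $\nu=1-TM-\xi$, where $1$ is the trivial real line bundle. The fibrewise cofibre sequence $S(\xi)_+\to S^0\to S^\xi$ has the boundary map $S^{\xi-1}\to S(\xi)_+$. We twist it by $\nu$ and compose with the equivariant Pontryagin--Thom collapse of $M$. This gives a map of spectra with $G$-action
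$$S^0\to M^{-TM}\to X^\nu,$$
that is, an element of $\pi_0((X^\nu)^{hG})$. Since $Y$ is finitely dominated, the norm map $Y^\nu=(X^\nu)_{hG}\to(X^\nu)^{hG}$ is an equivalence, see~\cite{Kle01}. We thus get a class $\rho\in\pi_0(Y^\nu)$.

Under the norm map, the transfer to $Y_C$ corresponds to the restriction to $C$. Over $M_{hC}$ the fibration $\xi$ is linear, and the map above is the equivariant collapse of the free $C$-manifold $S(p\lambda_1)\times M$. So the transfer of $\rho$ is the collapse of $Z$. In particular, $\rho$ defines a homology class of $Y$ whose transfer to $X$ is the fundamental class. The cap product with this class, with coefficients in $\Z[G]$, is the Poincar\'e duality isomorphism of $X$. Hence $Y$ is a Poincar\'e complex and $\rho$ has degree one.

Finally, by Lemma~\ref{lemma: stable} we can replace $\nu$ with the virtual vector bundle $1-TM-\theta$ without changing its vector bundle structure over $Y_C$.
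\end{proof}

\begin{cor}\label{corollary: smooth}
For every $n\geq 1$, the group $(\Z/p)^{5n+2}$ acts freely and smoothly on $Z^n\times L^3\times L^3$.
\end{cor}

\begin{proof}
We use the theorem of A.~Bak~\cite{Bak75} that the surgery groups $L^h_m(\Z[\pi])$ and $L^s_m(\Z[\pi])$ vanish if $m$ is odd and $\pi$ is a finite group of odd order.

Set $L'=S^3/\mu_{p^2}$ and $Y'=Y^n\times L'$. Since $\chi(L')=0$, the space $Y'$ is homotopy equivalent to a finite complex by the product formula for the finiteness obstruction~\cite{Ger66}. It is a Poincar\'e complex of odd dimension. It has a regular covering with group $(\Z/p)^{5n+1}$ which is homotopy equivalent to $Z'=Z^n\times L^3$.

By Proposition~\ref{proposition: normal} and transversality, there is a degree one normal map from a closed smooth manifold to $Y'$ whose covering is normally cobordant to the identity of $Z'$. By Bak's theorem and~\cite{Wal99}, we can assume that this normal map is a homotopy equivalence $\mathcal N\to Y'$. Let $\mathcal N'\to\mathcal N$ be the induced covering. Then the homotopy equivalence $\mathcal N'\to Z'$ is normally cobordant to the identity.

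Multiply this normal cobordism by $L^3$. It now has odd dimension, and its two ends are simple homotopy equivalences, since $\chi(L^3)=0$, see~\cite{KS65}. By Bak's theorem again, surgery relative to the boundary turns it into an $s$-cobordism. So $\mathcal N'\times L^3$ is diffeomorphic to $Z^n\times L^3\times L^3$. The deck transformations of the covering $\mathcal N'\times L^3\to\mathcal N\times L'$ give the required action.
\end{proof}

\end{document}
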